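\documentclass[12pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hmargin=2.75cm,vmargin=3.5cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\inner}[2]{\langle #1,#2\rangle}

\title{Singular and Lebesgue spectrum for cocycles of non-zero degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the skew product over an irrational rotation defined by a cocycle of non-zero degree. We show that a typical absolutely continuous cocycle has singular spectrum, which answers a question left open by Iwanik, Lema\'nczyk and Rudolph, and that every $C^1$ cocycle has Lebesgue spectrum.
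\end{abstract}

\section{Introduction and the main results}

Let $m$ be the Lebesgue measure on $\T=\R/\Z$, write $e(t):=\exp(2\pi i t)$, and fix an irrational number $\alpha$. A \emph{cocycle of degree} $d\in\Z$ is a continuous function $\varphi:\R\to\R$ with $\varphi(x+1)=\varphi(x)+d$. It defines the Anzai skew product $T_\varphi(x,z):=(x+\alpha,z+\varphi(x))$ on $\T^2$ and the unitary operator
\[
V_\varphi f(x):=e(\varphi(x))f(x+\alpha),\qquad f\in L^2(\T).
\]
Expansion in the variable $z$ splits the Koopman operator of $T_\varphi$ into the sum of the operators $V_{j\varphi}$, $j\in\Z$. We say that an operator has \emph{Lebesgue} (or \emph{singular}) spectrum if its maximal spectral type is equivalent (or singular) to $m$.

For $d\neq0$ and smooth $\varphi$, the spectrum of $V_\varphi$ is Lebesgue. Our subject is the following problem: \textit{How much regularity does this require? In particular, can an absolutely continuous cocycle of non-zero degree have singular spectrum?} The second question goes back to \cite{ILR} and is listed as open in the survey \cite{KL}, in the section on weighted operators over rotations.

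Let $\mathcal A_d$ be the set of absolutely continuous cocycles of degree $d$, with the complete metric $\|\varphi_1-\varphi_2\|_\infty+\|\varphi_1'-\varphi_2'\|_{L^1(\T)}$. For $d>0$ let $\mathcal A_d^+$ be the closed subset where $\varphi'\ge d/2$ almost everywhere.

\begin{theorem}\label{thm:singular}
Let $\alpha$ be irrational and $d\ne0$. For all $\varphi$ in a dense $G_\delta$ subset of $\mathcal A_d$, each operator $V_{j\varphi}$ has singular spectrum, and hence so does $T_\varphi$. If $d>0$, the same holds with $\mathcal A_d^+$ in place of $\mathcal A_d$.
\end{theorem}

\begin{theorem}\label{thm:lebesgue}
Let $\alpha$ be irrational and let $\varphi$ be a cocycle of non-zero degree. Assume that one of the following holds:
\begin{enumerate}[label=(\roman*)]
\item $\varphi$ is continuously differentiable;
\item $\varphi$ is absolutely continuous, $\varphi'\ge c>0$ almost everywhere, and $\int_\T\varphi'\log\varphi'\dd m<\infty$.
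\end{enumerate}
Then $V_{j\varphi}$ has Lebesgue spectrum for every $j\ne0$.
\end{theorem}

\subsubsection*{Several Remarks on Theorems \ref{thm:singular} and \ref{thm:lebesgue}}
\begin{enumerate}[label=\bf\arabic*.]
\item For cocycles with $\varphi'\ge c>0$, the two theorems locate the threshold on the Lebesgue scale: $\varphi'\in L^p$ forces Lebesgue spectrum if $p>1$, and does not if $p=1$. We do not know whether the positivity assumption can be removed from (ii), even for Lipschitz cocycles.

\item For absolutely continuous $\varphi$ of non-zero degree, the Fourier coefficients of the spectral measures of $V_\varphi$ tend to zero \cite{ILR}. For $j\ne0$, the spectrum in Theorem \ref{thm:singular} is therefore singular continuous.

\item The proof of Theorem \ref{thm:lebesgue} also covers Furstenberg transformations.

\begin{corollary}
Let $k\geq 2$. For $1\le i<k$ let $\varphi_i:\T^i\to\T$ be a $C^1$ map which has non-zero degree in its last variable. Then
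\[
(x_1,\dots,x_k)\mapsto\big(x_1+\alpha,\ x_2+\varphi_1(x_1),\ \dots,\ x_k+\varphi_{k-1}(x_1,\dots,x_{k-1})\big)
\]
has countable Lebesgue spectrum on the orthogonal complement of the functions of $x_1$.
\end{corollary}
\end{enumerate}

We take one tool from Yakir's work on recovering a lattice from its random perturbations \cite{Y}. To control an exponential sum at all frequencies at once, he treats the summands as a Wiener sequence, compares finite-window approximations of spectral measures through their \emph{affinity}
\[
\rho(\mu,\nu):=\int\Big(\frac{{\rm d}\mu}{{\rm d}\lambda}\Big)^{1/2}\Big(\frac{{\rm d}\nu}{{\rm d}\lambda}\Big)^{1/2}\dd\lambda,\qquad \lambda=\mu+\nu,
\]
and then lets the window grow. The affinity vanishes exactly when $\mu\perp\nu$, and the passage to the limit rests on a theorem of Coquet, Kamae and Mend\`es France.

\begin{theorema}[{\cite[Theorem 2]{CKM}; see also \cite[Appendix B]{Y}}]\label{thm:CKM}
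If finite positive measures $\mu_t,\nu_t$ on $\T$ converge weak-star to $\mu,\nu$, then $\limsup_t\rho(\mu_t,\nu_t)\le\rho(\mu,\nu)$.
\end{theorema}

We apply the affinity to the spectral measures generated by a cocycle, and use Theorem \ref{thm:CKM} in two ways. For Theorem \ref{thm:singular}, it shows that having small affinity with $m$ is an open condition on the cocycle. For Theorem \ref{thm:lebesgue}, it carries a lower bound on the affinity from finite windows to the limit. We never need pointwise bounds on the spectral density.

Lebesgue spectrum was established for affine cocycles by Anzai \cite{A}, and for a class of smooth perturbations of them by Kushnirenko \cite{Ku}. Iwanik, Lema\'nczyk and Rudolph \cite{ILR} proved it when $\varphi'$ has bounded variation. They also constructed a continuous cocycle of degree one and of bounded variation for which $V_\varphi$ has discrete spectrum. Later results assume, besides the continuity of $\varphi'$, that $\varphi'\in H^{1/2}$ (Iwanik \cite{I}) or that $\varphi'$ satisfies a Dini condition (Tiedra de Aldecoa \cite{T}, who also treats Furstenberg transformations). To our knowledge, the $C^1$ case had not been settled.

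Several other ingredients are borrowed. The category argument follows Simon \cite{S}, and the second moment test for singularity is the one used for Riesz products \cite{P}. Damping an operator by its positive commutator, and differentiating in the damping parameter, is Mourre's method \cite{M}. That method is behind \cite{T}, and it needs the errors at dyadic scales to be summable. We measure these errors in the Hellinger metric and need only their squares to be summable. Square-summability criteria for absolute continuity go back to Carleson \cite{C}, and in spectral theory see Deift and Killip \cite{DK}.

\section{Wiener sequences generated by a cocycle}

Put $\widehat\mu(n):=\int_\T e(-n\theta)\dd\mu(\theta)$. The \emph{spectral measure} of a vector $f$ for a unitary operator $V$ is the positive measure with Fourier coefficients $\inner{V^nf}{f}$. Define $\varphi^{(n)}$ for $n\in\Z$ by $\varphi^{(1)}=\varphi$ and the cocycle identity
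\begin{equation}\label{eq:cocycle}
\varphi^{(n+l)}(x)=\varphi^{(n)}(x)+\varphi^{(l)}(x+n\alpha).
\end{equation}
Let $\sigma_\varphi$ be the spectral measure of the constant function $1$ for $V_\varphi$. It is a probability measure, and
\begin{equation}\label{eq:coefficients}
\widehat\sigma_\varphi(n)=\int_\T e\big(\varphi^{(n)}(x)\big)\dd x .
\end{equation}

\begin{definition}
A bounded sequence $\xi:\Z\to\mathbb C$ is a \emph{Wiener sequence with spectral measure} $\mu$ if $\frac1{2N+1}\sum_{|n|\le N}\xi(n+l)\overline{\xi(n)}\to\widehat\mu(l)$ for each $l\in\Z$.
\end{definition}

By \eqref{eq:cocycle} and equidistribution, $n\mapsto e(\varphi^{(n)}(x))$ is a Wiener sequence with spectral measure $\sigma_\varphi$ for every $x$. The next lemma, which is standard, says that this one measure determines the spectral type.

\begin{lemma}\label{lem:reduction}
If $\sigma_\varphi\perp m$, then $V_\varphi$ has singular spectrum. If $\sigma_\varphi\ll m$, then $V_\varphi$ has Lebesgue spectrum.
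\end{lemma}

\begin{proof}
Let $M$ be multiplication by $e(x)$. Since $V_\varphi M=e(\alpha)MV_\varphi$, the spectral measure of each basis vector $M^k1$ is a rotation of $\sigma_\varphi$. So the maximal spectral type is singular in the first case and absolutely continuous in the second. The same relation shows that the type is invariant under rotation by $\alpha$. In the second case, the set where its density is positive has full measure by ergodicity.
\end{proof}

Complex conjugation exchanges $V_\varphi$ and $V_{-\varphi}$, and $V_0$ has discrete spectrum. From now on we may thus assume that $d\ge1$ and $j\ge1$.

\section{Perturbing the Cocycle by a Riesz Product}

Call a cocycle \emph{elementary} if $\varphi'$ is a trigonometric polynomial.

\begin{lemma}\label{lem:density}
Let $\chi_0$ be an elementary cocycle of degree $D\ge1$, and let $s,\kappa\in(0,1)$. There is a real trigonometric polynomial $h$ of mean zero such that
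\[
h'\ge-s,\qquad \|h'\|_{L^1(\T)}\le 2s,\qquad \rho(\sigma_{\chi_0+h},m)<\kappa .
\]
\end{lemma}

We first deduce Theorem \ref{thm:singular} and then prove the lemma.

\begin{proof}[Proof of Theorem \ref{thm:singular}]
By \eqref{eq:coefficients}, the map $\varphi\mapsto\sigma_{j\varphi}$ is weak-star continuous on $\mathcal A_d$. By Theorem \ref{thm:CKM}, the sets
\[
\mathcal U_{j,k}:=\{\varphi\in\mathcal A_d:\rho(\sigma_{j\varphi},m)<1/k\},\qquad j\ge1,\ k\ge2,
\]
are open. Elementary cocycles are dense in $\mathcal A_d$, as Fej\'er means show. Given such a cocycle $\varphi_0$, apply Lemma \ref{lem:density} to $\chi_0=j\varphi_0$ with $\kappa=1/k$. Then $\varphi_0+h/j$ lies in $\mathcal U_{j,k}$, within distance $4s$ of $\varphi_0$. So $\mathcal U_{j,k}$ is dense.

Elementary cocycles with $\min\varphi_0'>d/2$ are dense in $\mathcal A_d^+$: take Fej\'er means of the periodic part and multiply them by a constant slightly below $1$. For such $\varphi_0$ and small $s$, the bound $h'\ge-s$ keeps $\varphi_0+h/j$ in $\mathcal A_d^+$. So $\mathcal U_{j,k}\cap\mathcal A_d^+$ is dense in $\mathcal A_d^+$. Baire's theorem and Lemma \ref{lem:reduction} complete the proof.
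\end{proof}

\subsection{Proof of Lemma \ref{lem:density}}

A single resonant harmonic in $\chi_0'$ modulates the spectral measure by a small but definite amount. A Riesz product contains arbitrarily many such harmonics while its $L^1$ norm stays equal to one.

Let $\|t\|$ be the distance from $t$ to $\Z$. By Hurwitz's theorem, the set $\mathcal N:=\{q\ge1:q\|q\alpha\|<1/2\}$ is infinite. Put $a_*:=(s/\pi)^D/(2\cdot D!)$.

\begin{claim}\label{cl:step}
Let $\chi$ be an elementary cocycle of degree $D$, and let $Q$ be a real trigonometric polynomial of mean one. For $q\in\mathcal N$ with $q>\deg Q$, let $h_q$ be the mean zero primitive of $s\cos(2\pi qx)Q(x)$. There are complex numbers $a_q$ with $a_*\le|a_q|\le1$ such that, for each fixed $l\in\Z$, as $q\to\infty$ in $\mathcal N$,
\[
\widehat\sigma_{\chi+h_q}(l)\to\widehat\sigma_\chi(l),\qquad
\widehat\sigma_{\chi+h_q}(q+l)-a_q\,\widehat\sigma_\chi(l)\to0 .
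\]
\end{claim}

\begin{proof}
All error terms below are uniform in $x$. We have
\[
h_q(x)=s\,{\rm Re}\sum_{r}\widehat Q(r)\frac{e((q+r)x)}{2\pi i(q+r)}=O(1/q),
\]
and the first limit follows from \eqref{eq:coefficients}.

For $r\ne0$ we have $\|(q+r)\alpha\|\to\|r\alpha\|>0$. The Birkhoff sums of $e((q+r)x)$ are then bounded, so these terms contribute $O(1/q)$ to $h_q^{(q)}$. The term $r=0$ gives
\[
h_q^{(q)}(x)=\frac{s\beta_q}{2\pi}\sin 2\pi(qx+t_q)+O(1/q),\qquad
\beta_q:=\frac{\sin(\pi q\|q\alpha\|)}{q\sin(\pi\|q\alpha\|)}\in[2/\pi,1],
\]
for some real $t_q$. Since $\chi$ is elementary, $\chi(x)=Dx+{\rm const}+v(x+\alpha)-v(x)$ with a trigonometric polynomial $v$. Hence $\chi^{(q)}(x)=Dqx+A_q+o(1)$ with a real constant $A_q$. Set
\[
\Gamma_q(t):=e(Dt+A_q)\exp\big(is\beta_q\sin2\pi(t+t_q)\big),\qquad a_q:=\int_\T\Gamma_q\dd m .
\]
Then $|a_q|=|J_D(s\beta_q)|$, where $J_D$ is the Bessel function. Its power series gives $J_D(z)\ge(z/2)^D/(2\cdot D!)$ for $0<z\le1$, so $a_*\le|a_q|\le1$. Finally, \eqref{eq:cocycle} and $\|q\alpha\|\to0$ yield
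\[
\widehat\sigma_{\chi+h_q}(q+l)=\int_\T\Gamma_q(qx)\,e\big(\chi^{(l)}(x)\big)\dd x+o(1).
\]
The function $e(\chi^{(l)})$ is uniformly continuous and does not depend on $q$. Splitting $\T$ into $q$ equal arcs shows that the integral equals $a_q\widehat\sigma_\chi(l)+o(1)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:density}]
Fix an integer $K>9/(a_*\kappa)^2$, and put $\eta:=a_*^2/K$ and $Q_0:=1$. For $k=1,\dots,K$, apply Claim \ref{cl:step} to $\chi_{k-1}$ and $Q_{k-1}$ with a large $q_k\in\mathcal N$, and define
\[
\chi_k:=\chi_{k-1}+h_{q_k},\qquad Q_k(x):=Q_{k-1}(x)(1+\cos2\pi q_kx).
\]
Write $a_k$ for the number $a_{q_k}$ obtained at step $k$. Each $\chi_k$ is elementary, and each $Q_k$ is non-negative with mean one. The function $h:=\chi_K-\chi_0$ has derivative $s(Q_K-1)$, which gives the two bounds on $h'$.

At step $k$ we use the second limit of the claim with $l=0,-q_1,\dots,-q_{k-1}$. We use the first limit to keep the finitely many coefficients arranged at earlier steps almost unchanged. If $q_1<\dots<q_K$ are chosen successively large enough, then $\sigma:=\sigma_{\chi_K}$ satisfies
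\[
|\widehat\sigma(q_k)-a_k|\le\eta,\qquad |\widehat\sigma(q_k-q_i)-a_k\overline{a_i}|\le\eta\quad(i\ne k).
\]
Let $X(\theta):=\sum_k\overline{a_k}\,e(-q_k\theta)$ and $S:=\sum_k|a_k|^2$, so that $Ka_*^2\le S\le K$. Then
\[
\int|X|^2\dd m=S,\qquad \Big|\int X\dd\sigma-S\Big|\le K\eta,\qquad \int|X|^2\dd\sigma\le S+S^2+K^2\eta .
\]
It follows that $\int|X-S|^2\dd\sigma\le S+3K^2\eta\le4S$. We insert $S\le|X|+|X-S|$ into the integral defining $\rho(\sigma,m)$ and apply the Cauchy--Schwarz inequality:
\[
S\,\rho(\sigma,m)\le\Big(\int|X|^2\dd m\Big)^{1/2}+\Big(\int|X-S|^2\dd\sigma\Big)^{1/2}\le3\sqrt S .
\]
Thus $\rho(\sigma,m)\le3/(a_*\sqrt K)<\kappa$.
\end{proof}

\section{Damped Fourier Averaging of the Cocycle}

To cover the Corollary, we allow an extra coordinate. Let $\tau$ be an invertible measure-preserving map of a probability space $\Omega$, let $\beta:\Omega\to\T$ be measurable, and put
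\[
R(\omega,x):=(\tau\omega,\,x+\beta(\omega)),\qquad(\omega,x)\in\Omega\times\T .
\]
For Theorem \ref{thm:lebesgue}, $\Omega$ is a single point and $\beta=\alpha$. Integrals with no indicated domain are over $\Omega\times\T$, and a prime denotes $\partial_x$. Let $\varphi:\Omega\times\R\to\R$ be measurable, with $\varphi(\omega,\cdot)\in\mathcal A_d$ for every $\omega$. Assume that
\begin{equation}\label{eq:assumption}
\varphi'\ge c>0\quad\text{almost everywhere},\qquad\int\varphi'\log\varphi'<\infty .
\end{equation}
Let $Vf:=e(\varphi)\,f\circ R$, and let $\sigma$ be the spectral measure of $1$. Its Poisson integral is
\[
u(\zeta):={\rm Re}\Big(1+2\sum_{n\ge1}e(n\zeta)\inner{V^n1}{1}\Big)>0,\qquad\zeta=\theta+iy,\quad y>0 .
\]
Equivalently, $u(\zeta)=(1-e^{-4\pi y})\int|\sum_{n\ge0}e(n\zeta)V^n1|^2$. So $u(\cdot+iy)$ is the windowed spectral density of the sequences $V^n1(\omega,x)$, averaged over the starting point, with an exponential window of length about $1/y$.

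\begin{lemma}\label{lem:square}
Under assumption \eqref{eq:assumption}, $\displaystyle\int_0^\infty\!\!\int_\T y\,\frac{|\nabla u|^2}{u}\dd\theta\dd y<\infty$.
\end{lemma}

We postpone the proof and first derive the consequences.

\begin{lemma}\label{lem:ac}
Under assumption \eqref{eq:assumption}, $\sigma\ll m$.
\end{lemma}

\begin{proof}
Let $p$ be the density of the absolutely continuous part of $\sigma$. For $\kappa>0$ put
\[
A(y):=\int_\T\sqrt{u(\theta+iy)+\kappa}\dd\theta=\rho\big((u(\cdot+iy)+\kappa)m,\,m\big).
\]
Since $u$ is harmonic and periodic, $A''(y)=-\frac14\int_\T|\nabla u|^2(u+\kappa)^{-3/2}\dd\theta$. As $y\to\infty$, we have $A(y)\to\sqrt{1+\kappa}$, and $A'(y)\to0$ exponentially fast. We integrate twice and let $y\to0$. Theorem \ref{thm:CKM} gives
\[
\int_\T\sqrt{p+\kappa}\dd m=\rho(\sigma+\kappa m,m)\ge\sqrt{1+\kappa}-\frac14\int_0^\infty\!\!\int_\T\frac{y|\nabla u|^2}{(u+\kappa)^{3/2}}\dd\theta\dd y .
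\]
Since $p\ge2\sqrt\kappa\,(\sqrt{p+\kappa}-\sqrt\kappa)$, we obtain
\[
\int_\T p\dd m\ge2\sqrt\kappa\big(\sqrt{1+\kappa}-\sqrt\kappa\big)-\frac12\int_0^\infty\!\!\int_\T y\frac{|\nabla u|^2}{u}\cdot\frac{u\sqrt\kappa}{(u+\kappa)^{3/2}}\dd\theta\dd y .
\]
Let $\kappa\to\infty$. The first term tends to $1$. The last fraction is at most $1$ and tends to zero pointwise, so the double integral tends to zero by Lemma \ref{lem:square}. Hence $\int_\T p\dd m=1=\sigma(\T)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lebesgue}]
Both hypotheses pass from $\varphi$ to $j\varphi$, so we may take $j=1$. Case (ii) follows from Lemmas \ref{lem:ac} and \ref{lem:reduction}. In case (i), write $\varphi=d\cdot x+\psi$ and put
\[
\widetilde\varphi:=d\cdot x+\frac1N\sum_{n=0}^{N-1}\psi\circ R^n,\qquad v:=\sum_{n=0}^{N-1}\Big(1-\frac{n+1}N\Big)\psi\circ R^n .
\]
Then $\varphi=\widetilde\varphi+v-v\circ R$, so multiplication by $e(v)$ conjugates $V_{\widetilde\varphi}$ to $V_\varphi$. The function $\psi'$ is continuous with mean zero, and $R$ is uniquely ergodic. For large $N$, the derivative $\widetilde\varphi'$ is therefore bounded and at least $d/2$. This reduces (i) to (ii).
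\end{proof}

\begin{proof}[Proof of the Corollary]
The space in question is the sum of the invariant subspaces $L^2(\T^i)\,e(jx_{i+1})$ with $1\le i<k$ and $j\ne0$. On such a subspace the Koopman operator has the form $V$ above, where $\Omega=\T^{i-1}$, $x=x_i$, $R$ is the transformation of the first $i$ coordinates, and $\varphi$ is a measurable lift of $j\varphi_i$. After complex conjugation we may assume that the degree in $x$ is positive.

The map $R$ is uniquely ergodic \cite[Theorem 2.1]{F}, so the averaging in the previous proof lets us assume \eqref{eq:assumption}. Conjugating $V$ by a character of $\T^i$ only adds a function of $\omega$ to $\varphi$. By Lemma \ref{lem:ac}, every character has an absolutely continuous spectral measure. Multiplication by $e(x_1)$ shows, as in Lemma \ref{lem:reduction}, that the spectrum of $V$ is Lebesgue. There are infinitely many such subspaces, so the multiplicity is countable.
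\end{proof}

\subsection{Proof of Lemma \ref{lem:square}}

If $\varphi$ were analytic, we could move the contour in \eqref{eq:coefficients} from $x$ to $x+i\eps$ and get exponential decay. We use an approximate analytic extension instead. Throughout, $0<\eps\le1$, and the constants $C$ depend only on $c$ and $d$.

Let $G_\eps$ be the centered Gaussian density on $\R$ with variance $\eps^2$. With convolution in $x$, put
\[
b=b_\eps:=G_\eps*\varphi',\qquad \Phi=\Phi_\eps:=G_\eps*\varphi+i\eps b .
\]
The function $\varphi'$ is positive and has integral $d$ over each period, so
\begin{equation}\label{eq:b}
c\le b\le d\,(1+2G_\eps(0))\le 2d/\eps .
\end{equation}
For the same reason, the derivatives of $\Phi$ in $x$ and $\eps$ are bounded uniformly in $(\omega,x)$, and locally uniformly in $\eps$. By dominated convergence, $\Phi_\eps\to\varphi$ pointwise as $\eps\to0$. The heat equation $\partial_\eps G_\eps=\eps G_\eps''$ gives the defect in the Cauchy--Riemann equation:
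\[
E:=\partial_\eps\Phi-i\Phi'=2\eps b'+i\eps^2b''.
\]
We measure its size by $\delta(\eps):=(\int|E|^2/b)^{1/2}$.

\begin{claim}\label{cl:entropy}
$\displaystyle\int_0^1\delta(\eps)^2\,\frac{{\rm d}\eps}{\eps}<\infty$.
\end{claim}

This is a property of the heat flow alone, and we prove it in Appendix \ref{app}.

For $\zeta=\theta+iy$ with $y>-c\eps$, define the operator $Wf:=e(\zeta+\Phi)\,f\circ R$. By \eqref{eq:b}, $\|W\|\le e^{-2\pi(y+c\eps)}<1$. Put
\[
g:=(1-W)^{-1}1,\qquad g_*:=(1-W^*)^{-1}1,\qquad F_\eps(\zeta):=2\inner{g}{1}-1,\qquad u_\eps:={\rm Re}\,F_\eps .
\]
The function $F_\eps$ is a power series in $e(\zeta)$ with constant term $1$. Its coefficients are at most $2$ in modulus, and as $\eps\to0$ they converge to those of the series defining $u$. So $u_\eps$ is harmonic and has mean one on horizontal lines, and $u_\eps\to u$ together with its gradient, uniformly on each line $y={\rm const}>0$.

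Since $1=(1-W^*)g_*$, we have $\overline{F_\eps}=\inner{(1+W^*)g_*}{(1-W^*)g_*}$. Taking real parts,
\begin{equation}\label{eq:dissipation}
u_\eps=\|g_*\|^2-\|W^*g_*\|^2=\int\big(1-e^{-4\pi(y+\eps b)}\big)|g_*|^2>0 .
\end{equation}
We write $\dot u_\eps:=\partial_\eps u_\eps$. The next claim bounds the speed of the probability measures $u_\eps(\theta+iy)\dd\theta$ in the Hellinger metric.

\begin{claim}\label{cl:speed}
For $y\ge-c\eps/2$,
\[
\int_\T\frac{\dot u_\eps(\theta+iy)^2}{u_\eps(\theta+iy)}\dd\theta\le\frac{C\,\delta(\eps)^2}{\eps\,(y+c\eps)} .
\]
\end{claim}

\begin{proof}
Differentiating the resolvent gives $\partial_\eps F_\eps=4\pi i\inner{(\partial_\eps\Phi)Wg}{g_*}$. The series $g=\sum_{n\ge0}W^n1$ is periodic in $x$ and can be differentiated in $x$ term by term. Since $\partial_x$ commutes with composition by $R$, the equation $g=1+Wg$ gives
\[
g'=2\pi i\,(1-W)^{-1}\big(\Phi'\,Wg\big).
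\]
But $\inner{g'}{1}=0$ by periodicity, and so $\inner{\Phi'Wg}{g_*}=0$. Therefore
\begin{equation}\label{eq:derivative}
\partial_\eps F_\eps=4\pi i\inner{E\,Wg}{g_*} .
\end{equation}
For $y\ge-c\eps/2$ we have $y+\eps b\ge\eps b/2$. As $\eps b\le2d$, identity \eqref{eq:dissipation} implies that $\eps\int b|g_*|^2\le Cu_\eps$. Applying the Cauchy--Schwarz inequality to \eqref{eq:derivative}, we get
\[
\frac{\dot u_\eps^2}{u_\eps}\le\frac C\eps\int\frac{|E|^2}{b}\,|Wg|^2 .
\]
On the right, only $Wg$ depends on $\theta$. At every point of $\Omega\times\T$, Parseval's identity gives
\[
\int_\T|Wg|^2\dd\theta=\sum_{n\ge1}|W^n1|^2\le\sum_{n\ge1}e^{-4\pi n(y+c\eps)}\le\frac1{4\pi(y+c\eps)} .
\]
Integrating the previous inequality in $\theta$ proves the claim.
\end{proof}

Let $\|\cdot\|_y$ denote the norm in $L^2(\T,{\rm d}\theta)$ on the line ${\rm Im}\,\zeta=y$. Gradients are taken in $(\theta,y)$.

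\begin{claim}\label{cl:gradient}
For $y>0$ we have $\|\nabla\sqrt{u_1}\|_y\le C$ and
\[
\big\|\partial_\eps\nabla\sqrt{u_\eps}\big\|_y\le C\,\delta(\eps)\,\eps^{-1/2}(y+\eps)^{-3/2}.
\]
\end{claim}

\begin{proof}
Put $t:=(y+c\eps)/2$, and let $\ell$ be the horizontal line at height $y-t\ge-c\eps/2$. Above $\ell$, the functions $u_\eps$ and $\dot u_\eps$ are bounded and harmonic. At height $y$ they are therefore the convolutions of their values on $\ell$ with the Poisson kernel $P_t(\theta)=t/\pi(\theta^2+t^2)$, which satisfies $|\nabla P_t|=P_t/t$. In particular $|\nabla u_\eps|\le u_\eps/t$. For $\eps=1$ this gives the first bound, since $u_1$ has mean one.

Let $Z$ be the restriction of $\dot u_\eps^2/u_\eps$ to $\ell$. By the Cauchy--Schwarz inequality, at height $y$,
\[
|\dot u_\eps|\le(P_t*Z)^{1/2}u_\eps^{1/2},\qquad|\nabla\dot u_\eps|\le t^{-1}(P_t*Z)^{1/2}u_\eps^{1/2}.
\]
Hence
\[
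\big|\partial_\eps\nabla\sqrt{u_\eps}\big|=\bigg|\frac{\nabla\dot u_\eps}{2u_\eps^{1/2}}-\frac{\dot u_\eps\nabla u_\eps}{4u_\eps^{3/2}}\bigg|\le t^{-1}(P_t*Z)^{1/2}.
\]
As $(y-t)+c\eps=t$, Claim \ref{cl:speed} gives $\int_\T P_t*Z\dd\theta=\int_\T Z\dd\theta\le C\delta(\eps)^2/(\eps t)$. The second bound follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:square}]
We integrate Claim \ref{cl:gradient} over $\eps\in[\eps_0,1]$ and let $\eps_0\to0$. This yields
\[
y\,\|\nabla\sqrt u\|_y\le Cy+C\int_0^1\delta(\eps)\,k(\eps/y)\,\frac{{\rm d}\eps}\eps,\qquad k(r):=\frac{r^{1/2}}{(1+r)^{3/2}} .
\]
The integral is a convolution on the multiplicative group $(0,\infty)$, and $k\in L^1({\rm d}r/r)$. By Young's inequality and Claim \ref{cl:entropy},
\[
\int_0^1\!\!\int_\T y\,\frac{|\nabla u|^2}{u}\dd\theta\dd y=4\int_0^1\big(y\,\|\nabla\sqrt u\|_y\big)^2\,\frac{{\rm d}y}y<\infty .
\]
For $y\ge1$, the series defining $u$ gives $u\ge1/2$ and $|\nabla u|\le Ce^{-2\pi y}$, so this range also contributes a finite amount.
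\end{proof}

\appendix
\section{Proof of Claim \ref{cl:entropy}}\label{app}

Let $I(\eps):=\int(b_\eps')^2/b_\eps$. The heat equation and an integration by parts give de Bruijn's identity
\[
\frac{{\rm d}}{{\rm d}\eps}\int b_\eps\log b_\eps=-\eps I(\eps).
\]
By Jensen's inequality, $d\log d\le\int b_\eps\log b_\eps\le\int\varphi'\log\varphi'$. So \eqref{eq:assumption} implies that $\int_0^1\eps I(\eps)\dd\eps<\infty$.

Next, put $s:=\eps/\sqrt2$, so that $b_\eps=G_s*b_s$ and $b_\eps''=G_s'*b_s'$. The Cauchy--Schwarz inequality gives
\[
(b_\eps'')^2\le b_\eps\cdot\bigg(\frac{(G_s')^2}{G_s}*\frac{(b_s')^2}{b_s}\bigg).
\]
Since $\int_\R(G_s')^2/G_s\dd x=s^{-2}$, we get $\int(b_\eps'')^2/b_\eps\le2\eps^{-2}I(s)$. Thus
\[
\delta(\eps)^2=\int\frac{4\eps^2(b_\eps')^2+\eps^4(b_\eps'')^2}{b_\eps}\le4\eps^2I(\eps)+2\eps^2I(\eps/\sqrt2),
\]
and the right-hand side is integrable on $(0,1)$ against ${\rm d}\eps/\eps$. \qed

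\end{document}
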